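# Every abelian variety is Diophantine stable at every odd prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every abelian variety over a number field is $\ell$-Diophantine stable, in the sense of Mazur and Rubin, for every odd prime $\ell$. More generally, every nilpotent group of odd order is the Galois group of an extension in which the variety acquires no new points. The main step applies to any finite collection of irreducible $\ell$-adic Galois representations: one twist of order $\ell$ makes all their Selmer groups as small as duality allows.

## 1. Introduction

A variety $A$ over a number field $k$ is *$\ell$-Diophantine stable* if, for every $m\ge1$ and every finite set of places, there are infinitely many cyclic extensions $L/k$ of degree $\ell^m$, split at those places, with $A(L)=A(k)$.

### Previous results

* Mazur and Rubin, with an appendix by Larsen [MR], proved $\ell$-Diophantine stability for a positive-density set of $\ell$ when $A$ is a simple abelian variety whose geometric endomorphisms are all defined over $k$. For non-CM elliptic curves this gives all large $\ell$. In the remarks after their Theorem 1.3 they ask whether the two hypotheses on $A$ are necessary.
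* Fischer and Nordentoft [FN], building on [KN], proved rank stability for modular abelian varieties over $\mathbb Q$ of analytic rank zero. They treat abelian Galois groups whose order has only large prime factors, and all abelian groups for certain products of at most two elliptic curves.
* Pathak and Ray [PR] treated all $\ell$-groups, for $\ell\geq5$, and elliptic curves $E/\mathbb Q$ with $\mathrm{Sel}_\ell(E/\mathbb Q)=0$ and surjective mod $\ell$ representation.
* Smith [Sm] bounded the exponential moments of the rank of any abelian variety in cyclic extensions of degree $\ell$. His distribution theorem needs hypotheses on the residual representation, and for self-dual modules it covers only quadratic twists.

### New results

We remove all hypotheses on the abelian variety and on the odd prime. Unlike the results above, ours give no count of the extensions.

**Theorem A.** *Let $A$ be an abelian variety over a number field $k$. Let $H\neq1$ be a finite nilpotent group of odd order, and let $S$ be a finite set of places of $\mathbb Q$. There are infinitely many Galois extensions $L/\mathbb Q$ with group $H$, linearly disjoint from $k$ and split at $S$, such that*
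$$A(kL)=A(k).$$
*In particular, $A$ is $\ell$-Diophantine stable for every odd prime $\ell$. The same holds for every smooth projective geometrically connected curve of positive genus over $k$.*

This answers both questions of Mazur and Rubin. Under the parity conjecture, oddness cannot be dropped: an elliptic curve over $\mathbb Q$ of root number $-1$ gains rank in every quadratic field split at $\infty$ and at the bad primes.

Theorem A comes from a statement about Galois representations. Fix an odd prime $\ell$ and a primitive $\ell$-th root of unity $\zeta$. Put
$$F=\mathbb Q_\ell(\zeta),\qquad \mathcal O=\mathbb Z_\ell[\zeta],\qquad \pi=\zeta-1.$$
Let $S\supset\{\ell,\infty\}$ be finite, and write $G_v$ for a decomposition group at $v$.

A *Selmer datum* is a continuous irreducible finite-dimensional $F$-representation $V$ of $G_{\mathbb Q}$, unramified outside $S$, together with $\mathrm{End}_{G_\mathbb Q}(V)$-stable subspaces $L_v\subset H^1(G_v,V)$ for $v\in S$. Put
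$$\operatorname{ind}V=\sum_{v\in S}\bigl(\dim L_v-\dim H^0(G_v,V)\bigr).$$
Suppose $\chi:G_\mathbb Q\to\langle\zeta\rangle$ is trivial on $G_v$ for all $v\in S$. Let $\mathrm{Sel}(V\otimes\chi)\subset H^1(G_\mathbb Q,V\otimes\chi)$ consist of the classes that lie in $L_v$ for $v\in S$ and are unramified elsewhere.

Fix a number field $K_0$. Call such a $\chi$ *admissible* if it has order $\ell$ and ramifies only at primes that split completely in $K_0$.

**Theorem B.** *For any finitely many Selmer data $V_i$ there is an admissible $\chi$ with*
$$\dim_F\mathrm{Sel}(V_i\otimes\chi)\le\max(0,\operatorname{ind}V_i)\quad\text{for all }i.$$

### Method

We start from the idea of Keliher [K], who controls rank growth in a nonabelian extension by twisting over a resolvent field. He stays within a thin family of twists by adding several primes at once.

We likewise reduce to twists over an auxiliary field, restricted to characters that come from $\mathbb Q$. We add primes in blocks of $\ell$, so that their unwanted local effects cancel (§4).

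Working modulo $\pi$ cannot suffice in general. We therefore apply one such twist to a whole grid of characters at once (§5), and obtain control modulo high powers of $\pi$ (§§6–7).

Grids and iterated differences are due to Smith [Sm], and our interpolation ring resembles those of [KN]. The pigeonhole argument in §4 goes back to Neukirch [N]. The count of relations in §3 is in the style of Koch and of Y. Liu. For standard Galois cohomology we refer to [NSW].

## 2. Set-up

A bar denotes reduction modulo $\pi$. Fix a generator $\zeta_0$ of $\mu_\ell\subset\overline{\mathbb Q}$.

For a prime $p\equiv1\pmod\ell$, let $\varphi_p,\tau_p\in G_p$ be a Frobenius element and a generator of tame inertia, with $\tau_p(p^{1/\ell})=\zeta_0p^{1/\ell}$. Modulo wild inertia, $\varphi_p\tau_p\varphi_p^{-1}=\tau_p^p$.

Let $\chi_p$ be the character of order $\ell$ and conductor $p$ with $\chi_p(\tau_p)=\zeta$. It is trivial on $G_\infty$. For a prime $v\ne p$, it is trivial on $G_v$ if $p$ splits completely in $\mathbb Q(\mu_\ell,v^{1/\ell})$.

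### 2.1. A preliminary twist

Adding a prime to $S$, with the unramified local condition, changes neither the index nor the Selmer groups. So we may assume that $K_0/\mathbb Q$ is Galois and unramified outside $S$.

Let $\mathcal A\subset\prod_i\mathrm{End}_F(V_i)$ be the $\mathcal O$-algebra generated by $G_\mathbb Q$, and let $\rho_0:G_\mathbb Q\to\mathcal A^\times$ be the natural map. The algebra $\mathcal A$ is finite free over $\mathcal O$, and $\mathcal A\otimes F$ is semisimple. Let $K_1$ be the compositum of $K_0(\mu_{\ell^2})$ and the field cut out by $\rho_0\bmod\pi^2\mathcal A$.

Choose a prime $q_0\notin S$ with $\chi_0:=\chi_{q_0}$ admissible. Replace $V_i$ by $V_i\otimes\chi_0$ and $S$ by $S\cup\{q_0\}$. The local cohomology of the new $V_i$ at $q_0$ vanishes, so it suffices to prove Theorem B for the new data. Put $\rho=\rho_0\chi_0$. Note that $K_1$ is unramified at $q_0$.

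For finite $\Sigma\supset S$, let $G(\Sigma)$ be the Galois group over $\mathbb Q$ of the maximal pro-$\ell$ extension of $K_1$ unramified outside $\Sigma$. It is topologically finitely generated. Its cohomology on finite $\ell$-primary modules equals that of $G_{\mathbb Q,\Sigma}$ [NSW, §10.4], so Poitou–Tate duality and the Euler characteristic formula apply to it.

Fix $g_1,\dots,g_{n_1}\in G_\mathbb Q$ generating $G(S)$, and put $n=n_1+|S|$.

### 2.2. Matrices

Let $R$ be a module-finite $\mathcal O$-algebra. Let $\Pi\to R^\times$ be a continuous homomorphism from a finitely generated profinite group. Write $\Omega(\Pi,R)$ for the base change to $R$ of the augmentation ideal of $\mathcal O[[\Pi]]$.

This is a finitely generated left $R$-module, generated by the values $[\sigma]$ of a universal cocycle. For finitely generated $R$-modules $Y$,
$$\mathrm{Hom}_R(\Omega(\Pi,R),Y)=Z^1(\Pi,Y).$$
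Put
$$\Omega_0=\bigoplus_{v\in S}\Omega(G_v,\mathcal A)\oplus\mathcal A^{n_1},\qquad Z_0=\Omega_0/\text{torsion}.$$

Let $N$ be a large integer, and put $Z_1=\dots=Z_N=\mathcal A$. Our matrices have rows $a\in\{s_1,\dots,s_n\}\sqcup\{1,\dots,N\}$, where the $s_i$ are for now just labels. They have columns $b\in\{0,\dots,N\}$. Set
$$J(a,b)=\{a,b\}\cap\{1,\dots,N\},\qquad \mathbb M_{ab}=\pi^{-|J(a,b)|}Z_b,\qquad \mathbb M=\bigoplus_{a,b}\mathbb M_{ab}.$$
For distinct $j,k\in\{1,\dots,N\}$, let $\mathrm{pr}_{jk}$ be the projection that deletes rows $j,k$ and columns $j,k$.

Let $V$ be one of the $V_i$. Let $D=\mathrm{End}_{G_\mathbb Q}(V)$, a division algebra, and let $\Delta$ be its maximal order. Choose a lattice $T\subset V$ stable under $\mathcal A$ and $\Delta$. Inside
$$\mathrm{Hom}_{\mathcal A}(Z_0,T)=\bigoplus_{v\in S}Z^1(G_v,T)\oplus T^{n_1},$$
let $T_0$ be the submodule of elements whose local classes lie in the $L_v$. Put $C=T_0\oplus T^N$ and $C'=T^{n+N}$. These are free $\Delta$-modules.

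Regard the coordinates $c_b$ of $c\in C$ as maps $Z_b\to T$, and define
$$\Phi_V:\mathbb M\to\mathrm{Hom}_\Delta(C,C'),\qquad \Phi_V(M)(c)=\Bigl(\pi^2\sum_bc_b(M_{ab})\Bigr)_a .$$
The cocycles with class in $L_v$ form a space of dimension $\dim L_v+\dim V-\dim H^0(G_v,V)$. Hence
$$\dim_F(C\otimes F)-\dim_F(C'\otimes F)=\operatorname{ind}V.\tag{1}$$

By semisimplicity, the maps $Z_0\otimes F\to\mathrm{Hom}_D(T_0\otimes F,V)$ and $\mathcal A\otimes F\to\mathrm{End}_D(V)$ are surjective. Since $\Phi_V$ is defined entry by entry, there is an integer $\kappa\ge1$, **independent of $N$**, such that for every $V=V_i$,
$$\pi^{\kappa-1}\mathrm{Hom}_\Delta(C,C')\subset\Phi_V(\mathbb M).\tag{2}$$

Call $M\in\mathbb M$ *realized* if there is an admissible $\chi$ such that, for every $V=V_i$,
$$\dim\mathrm{Sel}(V\otimes\chi)+\dim V\le\dim_F\ker(\Phi_V(M)\otimes F).\tag{3}$$

### 2.3. Grids

Let $X=X_1\sqcup\dots\sqcup X_N$ be a finite set. Define
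$$\Lambda=\mathcal O[x_p:p\in X]\big/\bigl(x_p^2-\pi x_p,\ \ x_px_{p'}\text{ for }p\neq p'\text{ in the same }X_j\bigr).$$
A *transversal of* $U\subset\{1,\dots,N\}$ is a set consisting of one element from each $X_j$ with $j\in U$. The monomials $x^I=\prod_{p\in I}x_p$, for $I$ a transversal of some $U$, form an $\mathcal O$-basis of $\Lambda$.

A *vertex* $t\in\prod_jX_j$ gives an evaluation $\Lambda\to\mathcal O$. It sends $x_p$ to $\pi$ if $p\in t$, and to $0$ otherwise. Write $M(t)\in\mathbb M$ for the value of $M\in\mathbb M\otimes_{\mathcal O}\Lambda$.

The arithmetic content of the proof is the following.

**Proposition 1.** *For every $Q$ there are sets $X_1,\dots,X_N$ of size $Q$, an element $M^0\in\overline{\mathbb M}\otimes\bar\Lambda$, and an $\mathbb F_\ell$-subspace $\mathcal D\subset\overline{\mathbb M}\otimes\bar\Lambda$ with the following properties.*

*(a) For each $\delta\in\mathcal D$, the element $M^0+\delta$ has a lift $M_\delta\in\mathbb M\otimes\Lambda$ such that every $M_\delta(t)$ is congruent modulo $\pi^{N+1}$ to a realized matrix.*

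*(b) Let $j\ne k$, let $a,b\notin\{j,k\}$, and let $m\in\overline{\mathbb M}_{ab}$. Let $I$ be a transversal of $J(a,b)\cup\{j,k\}$. Then there are $E,E'\in\overline{\mathbb M}\otimes\bar\Lambda$ with $\mathrm{pr}_{jk}E=x^Im$ such that*
$$x^{I'}\bigl(E+(-1)^{|I'|}E'\bigr)\in\mathcal D\quad\text{for every transversal $I'$ with }|I'|>N/2.$$

We prove this in §§3–5.

## 3. Generators and relations

By Chebotarev, choose the primes $p\in X$ successively, outside $S$, so that:

* $p$ splits completely in $K_1$, and $\rho(\varphi_p)\equiv1\pmod{\pi^{N+2}\mathcal A}$;
* $\chi_p$ is trivial on $G_v$ for every $v\in S\cup X\setminus\{p\}$.

Each choice only requires complete splitting in a number field.

Let $K$ be the compositum of $K_1$ and the fields cut out by the $\chi_p$. Put
$$\Gamma=\mathrm{Gal}(K/\mathbb Q)=\mathrm{Gal}(K_1/\mathbb Q)\times\prod_{p\in X}\langle\tau_p\rangle,\qquad B=\mathbb F_\ell[\Gamma].$$
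Enlarge $X$ to a finite set $P$, disjoint from $S$, by adding primes that split completely in $K$ and whose prime divisors generate $\mathrm{Cl}(K)$. Put $\Sigma=S\cup P$ and $G=G(\Sigma)$. For $p\in P$, choose $\varphi_p$ to be trivial in $\Gamma$.

The formula
$$\Psi(\sigma)=\prod_{p\in X}\Bigl(1+\frac{\chi_p(\sigma)-1}{\pi}\,x_p\Bigr)$$
defines a character $G\to\Lambda^\times$. Its value at a vertex $t$ is $\chi_t=\prod_{p\in t}\chi_p$.

Let $R=\mathcal A\otimes\Lambda$, with $G$ acting through $\rho\Psi$. Reduction gives a surjective ring homomorphism $B\to\bar R$, sending $\tau_p-1$ to $x_p$ for $p\in X$.

Let $\mathcal F$ be the free profinite product of the $G_v$ for $v\in S$ and the free profinite group on symbols $g_1,\dots,g_{n_1}$ and $\tau_p$ for $p\in P$. There is an evident map $\iota:\mathcal F\to G_\mathbb Q$.

The composite $\mathcal F\to G$ is surjective. Indeed, its image surjects onto $G(S)$, and so contains lifts of all elements of $\mathrm{Gal}(K_1/\mathbb Q)$. Consider the Frattini quotients of the pro-$\ell$ groups over $K_1$ inside $G$ and $G(S)$. The kernel of the map between them is generated by the $\mathrm{Gal}(K_1/\mathbb Q)$-conjugates of the $\tau_p$. The Frattini argument now applies.

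Let $\mathcal N=\ker(\mathcal F\to G)$. For $p\in P$, choose $\tilde\varphi_p\in\mathcal F$ above $\varphi_p\in G$, and put
$$r_p=\tilde\varphi_p\tau_p\tilde\varphi_p^{-1}\tau_p^{-p}\in\mathcal N.$$
Let $\mathcal P$ be the largest elementary abelian $\ell$-quotient of $\mathcal N$ on which $\mathcal F$ acts through $\Gamma$. It is a $B$-module.

**Lemma 2.** *There are $s_1,\dots,s_n\in\mathcal N$ such that, for every $p_1\in P$, the $s_i$ together with the $r_p$ for $p\ne p_1$ form a $B$-basis of $\mathcal P$.*

*Proof.* Let $Y$ be a $B$-module of finite dimension $d$. Inflation–restriction and the cohomology of free products [NSW, §4.1] give the exact sequence
$$0\to Z^1(G,Y)\to Z^1(\mathcal F,Y)\to\mathrm{Hom}_B(\mathcal P,Y)\to H^2(G,Y)\to\bigoplus_{v\in S}H^2(G_v,Y)\to0.\tag{4}$$
The last map is onto by Poitou–Tate duality, since $P\neq\emptyset$.

Let $d^-$ be the dimension of the $(-1)$-eigenspace of complex conjugation on $Y$. By the Euler characteristic formulas, $\dim Z^1-\dim H^2$ equals

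* $d+d^-$ for $G$;
* $2d$ for $G_\ell$;
* $d^-$ for $G_\infty$;
* $d$ for the other $G_v$.

Hence $\dim\mathrm{Hom}_B(\mathcal P,Y)=(n+|P|-1)d$. Taking $Y=B$ shows that $\mathcal P$ is finite. The formula also shows that the left exact functor $\mathrm{Hom}_B(\mathcal P,-)$ is exact, so $\mathcal P$ is projective. Taking $Y$ simple shows that $\mathcal P$ is free of rank $n+|P|-1$.

Let $p\in P$. Since $p\equiv1\pmod{\ell^2}$, we have $1+\tau_p+\dots+\tau_p^{p-1}=1$ in $B$. So every $\xi\in Z^1(\mathcal F,Y)$ satisfies
$$\xi(r_p)=(1-\tau_p)\,\xi(\tilde\varphi_p).\tag{5}$$
The same computation in the presentation of the tame local group identifies $H^2(G_p,Y)$ with $Y/(\tau_p-1)Y$. Up to sign, the class of $f\in\mathrm{Hom}_B(\mathcal P,Y)$ restricts to $f(r_p)$.

Now let $Y$ be simple. Then each $\tau_p$ acts trivially. By (4) and Poitou–Tate duality, the image of $f\mapsto(f(r_p))_{p\in P}$ is the annihilator in $Y^P$ of $\mathrm{Hom}_G(Y,\mu_\ell)$. If $Y\not\cong\mu_\ell$, this is all of $Y^P$. If $Y=\mu_\ell$, it is a hyperplane whose equation involves every coordinate.

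Write $B/\mathrm{rad}\,B=\mathbb F_\ell\times B'$, with the first factor corresponding to $\mu_\ell$. We choose the $s_i$ over each factor.

* Over $B'$, the $r_p$ are linearly independent. Take $s_1=\sum_pr_p$, and let $s_2,\dots,s_n$ be a basis of a complement of the span of the $r_p$.
* Over $\mathbb F_\ell$, any $|P|-1$ of the $r_p$ form a basis of their span. Let $s_1,\dots,s_n$ be a basis of a complement.

Lift these choices to $\mathcal N$ and apply Nakayama's lemma. ∎

Put
$$\Xi=\bigoplus_{v\in\Sigma}Z^1(G_v,B)\oplus B^{n_1}.$$
An element $\xi\in\Xi$ determines a cocycle on $\mathcal F$, also written $\xi$. It is given by $\xi_v$ on $G_v$ for $v\in S$, by the last component on the $g_i$, and by $\xi_p(\tau_p)$ on $\tau_p$.

Every cocycle $\mathcal F\to B$ arises in this way from some $\xi$ with $\xi_p(\varphi_p)=0$ for all $p\in P$. Indeed, any lift of $\tau_p$ to $B\rtimes\Gamma$ has order dividing $\ell^2$, which divides $p-1$.

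Let $\mathcal R=\{s_1,\dots,s_n\}\sqcup X$. Define $\langle\xi\rangle\in\bar R^{\mathcal R}$ by
$$\langle\xi\rangle_{s_i}=\xi(s_i),\qquad\langle\xi\rangle_p=\xi(\tilde\varphi_p)-\xi_p(\varphi_p).$$

**Lemma 3.** *Let $p_1\in X$ and $\alpha\in\mathcal R\setminus\{p_1\}$. There is $\xi\in\Xi$ with $\langle\xi\rangle_\alpha=x_{p_1}$ and $\langle\xi\rangle_{\alpha'}=0$ for $\alpha'\notin\{\alpha,p_1\}$.*

*Proof.* Define $f:\mathcal P\to B$ on the basis of Lemma 2 that omits $r_{p_1}$. If $\alpha=s_i$, send $s_i$ to $\tau_{p_1}-1$. If $\alpha=q\in X$, send $r_q$ to $(1-\tau_q)(\tau_{p_1}-1)$. Send all other basis elements to $0$.

Since $\tau_{p_1}$ is central, all values of $f$ lie in $(\tau_{p_1}-1)B$. Thus $f(r_p)\in(\tau_p-1)B$ for every $p\in P$, including $p_1$. So the class of $f$ in $H^2(G,B)$ is trivial at every place of $\Sigma$.

By Shapiro's lemma and Kummer theory, the group of such classes is $\mathrm{Cl}(\mathcal O_{K,\Sigma})/\ell=0$. By (4), $f$ extends to a cocycle on $\mathcal F$. Represent it by $\xi\in\Xi$ with all $\xi_p(\varphi_p)=0$.

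For $p\in X$, equation (5) determines $\xi(\tilde\varphi_p)$ modulo $(\tau_p-1)^{\ell-1}B$. This ideal maps to zero in $\bar R$, because $\ell\geq3$ and $x_p^2=0$ there. The lemma follows. ∎

## 4. Blocks of auxiliary primes

Let $\mathcal C$ be the Galois group of the maximal elementary abelian $\ell$-extension of $K$ unramified outside $\Sigma$.

**Lemma 4.** *There is a surjective homomorphism $\gamma:\Xi\to\mathcal C$ with the following property. Let $\xi\in\Xi$, and let $W_0$ be a finite set of primes outside $\Sigma$ that split completely in $K$. Then there are a prime $w\notin\Sigma\cup W_0$ split completely in $K$, a choice of $G_w$, and a cocycle $u_w:G_\mathbb Q\to B$ such that:*

1. *$u_w$ is unramified outside $\Sigma\cup\{w\}$, and $u_w(\tau_w)=1$;*
2. *$u_w|_{G_v}$ is cohomologous to $\xi_v$ for $v\in\Sigma$;*
3. *$\varphi_w$ maps to $\gamma(\xi)$ in $\mathcal C$;*
4. *the elements $u_w(\varphi_{w'})\in B$, for $w'\in W_0$, take arbitrarily prescribed values.*

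*Proof.* Shapiro's lemma and the choice of $\zeta_0$ give compatible identifications
$$H^1(G_\mathbb Q,B)=K^\times/K^{\times\ell},\qquad H^1(G_v,B)=\prod_{\mathfrak p\mid v}K_\mathfrak p^\times/K_\mathfrak p^{\times\ell}.$$
Use weak approximation and the existence of degree-one primes in ray classes. They give $\alpha\in K^\times$ with the required classes above $\Sigma\cup W_0$, whose divisor away from these places is a single degree-one prime $\mathfrak w$.

Let $u_w$ represent $\alpha$, and choose $G_w$ above $\mathfrak w$. Properties 1, 2 and 4 hold. Artin reciprocity gives property 3 with
$$\gamma(\xi)=-\sum_{\mathfrak p\mid\Sigma}\mathrm{rec}_\mathfrak p(\xi_\mathfrak p).$$
This map is onto because $\mathrm{Cl}(\mathcal O_{K,\Sigma})=0$. ∎

We say that such a $w$ has *type* $\xi_w=\xi$. Put $\mathsf C_{ww'}=u_{w'}(\varphi_w)\in B$.

Let $\omega$ be the mod $\ell$ cyclotomic character, and let $*$ be the anti-involution of $B$ given by $g^*=\omega(g)g^{-1}$. There is a function $\beta$ such that for any two such primes, **including when $w=w'$**,
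$$\mathsf C_{ww'}=\mathsf C_{w'w}^*+\beta(\xi_w,\xi_{w'}).\tag{6}$$

To prove (6), note that $(y,y')\mapsto y^*y'$ is an equivariant pairing $B\times B\to B_{\mathrm{triv}}\otimes\mu_\ell$. Let $v\notin\Sigma$ be a prime that splits completely in $K$. By the tame symbol formula, the local invariant of $u_w\cup u_{w'}$ at $v$ is, up to a universal sign,
$$u_w(\tau_v)^*u_{w'}(\varphi_v)-u_w(\varphi_v)^*u_{w'}(\tau_v).$$
The invariants at $\Sigma$ depend only on the types, and those outside $\Sigma\cup\{w,w'\}$ vanish. The sum of all invariants is zero, which gives (6).

We cannot prescribe the diagonal entries $\mathsf C_{ww}$. The next lemma arranges for them to cancel.

**Lemma 5.** *Let finitely many triples $(\xi_h,\xi_h',z_h)\in\Xi\times\Xi\times B$ be given. There is a set of primes $W=\bigsqcup_h(W_h\sqcup W_h')$ as in Lemma 4, where the blocks $W_h$ and $W_h'$ consist of $\ell$ primes of types $\xi_h$ and $\xi_h'$ respectively, such that the $W\times W$ matrix $\mathsf C$ equals $\mathsf C^0+\mathsf C^1$, where:*

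* *$\mathsf C^0$ is constant on each product of two blocks;*
* *for each $h$ there is one pair $(w,w')\in W_h\times W_h'$ with $\mathsf C^1_{ww'}=z_h$ and $\mathsf C^1_{w'w}=z_h^*$, and all other entries of $\mathsf C^1$ vanish.*

*Proof.* Treat the triples in turn. Require each new cocycle to vanish at $\varphi_w$ for all primes $w$ kept from earlier triples. By (6), the entries of $\mathsf C$ between different triples are then constant on products of blocks.

Consider one triple $(\xi,\xi',z)$. First choose a long sequence $w_1,w_2,\dots$ of type $\xi$ with
$$\mathsf C_{w_iw_j}=\mathsf C_{w_iw_i}\qquad(i<j).$$
Applying (6) twice gives
$$\mathsf C_{w_jw_i}=\mathsf C_{w_iw_i}^*+\beta(\xi,\xi)=\mathsf C_{w_iw_i}.$$
Next choose an equally long sequence $w_1',w_2',\dots$ of type $\xi'$ in the same way. Require also that $\mathsf C_{w_iw_j'}$ be $z$ if $i=j$, and $0$ otherwise.

Since $B$ is finite, the pair $(\mathsf C_{w_iw_i},\mathsf C_{w_i'w_i'})$ takes the same value at $2\ell-1$ indices. Keep the $w_i$ for the first $\ell$ of these indices, and the $w_i'$ for the last $\ell$. Exactly one index is used twice. Equation (6) supplies the remaining entries. ∎

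## 5. Proof of Proposition 1

### 5.1. Definition of $M^0$ and $\mathcal D$

Put
$$Z=\Omega(\mathcal F,R)=(\Omega_0\otimes\Lambda)\oplus\bigoplus_{p\in P}R\,[\tau_p],$$
and let $\theta:\bar Z\to\Omega(G,\bar R)$ be the natural surjection.

We define a $\Lambda$-linear map $\mathfrak m:Z^{\mathcal R}\to\mathbb M\otimes\Lambda$. Take $\mathbf z\in Z^{\mathcal R}$, an entry $(a,b)$, and a transversal $I=(p_j)$ of $J(a,b)$. Define $\mathbf z_{ab,I}\in Z_b\otimes\Lambda$ in two steps.

* Select the component of $\mathbf z$ indexed by $s_i$ if $a=s_i$, and by $p_a$ otherwise.
* Take its image in $Z_0\otimes\Lambda$ if $b=0$, and its coefficient of $[\tau_{p_b}]$ otherwise.

Set
$$\mathfrak m(\mathbf z)_{ab}=\pi^{-|J(a,b)|}\sum_Ix^I\,\mathbf z_{ab,I}.$$
Thus $\mathfrak m(\mathbf z)(t)$ is obtained by evaluating $\mathbf z$ at $t$ and discarding the rows and columns indexed by primes outside $t$.

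Let $\mathbf z^0_{s_i}=[s_i]$ and $\mathbf z^0_p=[\tilde\varphi_p]$. Put $M^0=\mathfrak m(\mathbf z^0)\bmod\pi$.

On $G_K$, the universal cocycle to $\Omega(G,\bar R)$ is a homomorphism that factors through $\mathcal C$. Let
$$\Xi^+=\{(\xi,y)\in\Xi\times\bar Z:\ \theta(y)=[\gamma(\xi)]\}.$$
Let $\mathcal D$ be the image under $\mathfrak m$ of the $\mathbb F_\ell$-span of the elements
$$x^{I'}\bigl(\langle\xi\rangle\,y'+(-1)^{|I'|}\langle\xi'\rangle\,y\bigr)\in\bar Z^{\mathcal R},\tag{7}$$
where $(\xi,y),(\xi',y')\in\Xi^+$ and $|I'|>N/2$.

### 5.2. Property (b)

Let $p_j,p_k$ be the elements of $I$ in $X_j,X_k$. Let $\alpha\in\mathcal R$ be the row selected by $a$ and $I$. By Lemma 3, choose $(\xi,y)\in\Xi^+$ with $\langle\xi\rangle_\alpha=x_{p_j}$ and with $\langle\xi\rangle$ zero outside $\{\alpha,p_j\}$.

Write $m=\pi^{-|J(a,b)|}m_0$ with $m_0\in\bar Z_b$. Lift $m_0$ to $y_0\in\bar Z$, in the summand selected by $b$ and $I$. Let $\partial:\bar Z\to\bar R$ be the linear map $[\sigma]\mapsto\sigma-1$, and put
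$$y'=x_{p_k}y_0-\partial(y_0)[\tau_{p_k}].$$

The set $[\mathcal C]\subset\Omega(G,\bar R)$ is a $B$-submodule, hence an $\bar R$-submodule. For $\tau=\tau_{p_k}$ and any $\sigma$, it contains
$$[\tau\sigma\tau^{-1}\sigma^{-1}]=(\tau-1)[\sigma]-(\sigma-1)[\tau],$$
because $\tau$ is central in $\Gamma$. By linearity it contains $\theta(y')$. Since $\gamma$ is onto, $(\xi',y')\in\Xi^+$ for some $\xi'$.

Take $E=\mathfrak m(\langle\xi\rangle y')$ and $E'=\mathfrak m(\langle\xi'\rangle y)$. Outside row $j$ and column $k$, the only nonzero entry of $E$ is $x^Im$. This proves (b).

### 5.3. Property (a)

The character $\chi_0$ is nontrivial on $\mathcal C$, since $K$ is unramified at $q_0$. So the pairs with $\chi_0(\gamma(\xi))=\zeta$ generate the group $\Xi^+$. The expression (7) is biadditive in the two pairs. Hence any $\delta\in\mathcal D$ can be written as $\delta=-\mathfrak m(\mathbf d)$, where
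$$\mathbf d=\sum_h\bigl(\langle\xi_h\rangle z_hy_h'+\langle\xi_h'\rangle z_h^*y_h\bigr).$$
Here $\chi_0(\gamma(\xi_h))=\chi_0(\gamma(\xi_h'))=\zeta$, and $z_h=\prod_{p\in I_h}(\tau_p-1)$ for a transversal $I_h$ with $|I_h|>N/2$. We have used that $z_h$ and $z_h^*$ map to $x^{I_h}$ and $(-1)^{|I_h|}x^{I_h}$ in $\bar R$.

Let $\mathfrak J\subset\bar R$ be the ideal generated by the monomials of degree greater than $N/2$. Then $\mathfrak J^2=0$.

**The twist.** Choose $W$ by Lemma 5, and put $G'=G(\Sigma\cup W)$. With $\epsilon:B\to\mathbb F_\ell$ the augmentation, define the character
$$\eta(\sigma)=\zeta^{\sum_{w\in W}\epsilon(u_w(\sigma))}.$$
Each block contains $\ell$ primes of one type, so $\eta$ is trivial on $G_v$ for $v\in\Sigma$. For $w\in W$ we have $\eta(\tau_w)=\zeta$. Also $\eta(\varphi_w)=1$, because the row sums of $\mathsf C^0$ vanish and $\epsilon(z_h)=\epsilon(z_h^*)=0$. Each $\chi_t\eta$ is admissible.

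Since $w$ splits in $K$ and $\chi_0(\varphi_w)=\zeta$, we have $\Psi(\varphi_w)=1$ and
$$d_w:=(\rho(\varphi_w)-1)/\pi\in1+\pi\mathcal A .$$
Let $G'$ act on $R$ through $\rho\Psi\eta$, and put
$$\mathcal X=\Omega(G',R)\big/\bigl\langle[\varphi_w]-d_w[\tau_w]:w\in W\bigr\rangle.$$

**Adjusting the generators.** On $\ker(G_\mathbb Q\to G)$, the cocycle $u=(u_w)_w$ is a homomorphism onto $B^W$. Surjectivity follows by evaluating on conjugates of the $\tau_w$. For $g$ in this kernel,
$$u(g\sigma)=u(g)+u(\sigma),\qquad u(g\sigma g^{-1})=u(\sigma)+(1-\sigma)u(g).$$
Multiply each $g_i$ by a suitable such $g$, and conjugate each $G_v$ for $v\in\Sigma$ by one. This gives a map $\iota':\mathcal F\to G_\mathbb Q$ and elements $\varphi_p'$, with the same images in $G$ as before, such that
$$u_w\circ\iota'=\xi_w,\qquad u_w(\varphi_p')=(\xi_w)_p(\varphi_p).$$
In particular $\eta\circ\iota'=1$. So $\iota'$ induces an $R$-linear map $\Theta:Z\to\mathcal X$.

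**Computation modulo $\pi$.** A homomorphism from $\mathcal X$ to a finite $\bar R$-module $Y$ is a cocycle $c:G'\to Y$ with $c(\varphi_w)=c(\tau_w)$ for all $w\in W$.

Every cocycle on $G'$ is uniquely of the form $c=c_0+\sum_wu_we_w$, where $e_w=c(\tau_w)$ and $c_0\in Z^1(G,Y)$. The conditions at $W$ become
$$(1-\mathsf C)(e_w)_w=\bigl(c_0(\gamma(\xi_w))\bigr)_w.$$
The blocks have size $\ell$. Hence $(\mathsf C^0)^2=0$, and $\mathsf C^0$ annihilates every row or column vector that is constant on blocks. Since $\mathsf C^1$ has entries in $\mathfrak J$, over $\bar R$ we have
$$(1-\mathsf C)^{-1}=(1+\mathsf C^0)+(1+\mathsf C^0)\mathsf C^1(1+\mathsf C^0).$$
Thus $c\mapsto c_0$ is a bijection, and it identifies $\bar{\mathcal X}$ with $\Omega(G,\bar R)$.

If a row vector $\mathbf f$ and a column vector $\mathbf y$ are both constant on blocks, then $\mathbf f\mathbf y=0$. So $\mathbf f(1-\mathsf C)^{-1}\mathbf y=\mathbf f\,\mathsf C^1\mathbf y$. Taking $\mathbf f=(\xi_w(\sigma))_w$ gives
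$$\bar\Theta=\theta\circ(1+\nu),$$
where $\nu:\bar Z\to\mathfrak J\bar Z$ is the linear map with
$$\nu[\sigma]=\sum_h\bigl(\xi_h(\sigma)z_hy_h'+\xi_h'(\sigma)z_h^*y_h\bigr).$$
The same calculation, with $(\xi_w)_p(\varphi_p)$ in place of $\xi_w(\sigma)$, computes $[\varphi_p']\in\bar{\mathcal X}$.

Now $\nu$ vanishes on $\mathfrak J\bar Z$. So $\bar\Theta$ is onto, and it agrees with $\theta$ on $\mathfrak J\bar Z$. Using $\theta[s_i]=0$ and $\theta[\tilde\varphi_p]=[\varphi_p]$, we obtain
$$\bar\Theta(\mathbf z^0_{s_i}-\mathbf d_{s_i})=0,\qquad\bar\Theta(\mathbf z^0_p-\mathbf d_p)=[\varphi_p']\quad(p\in X).$$

**Lifting.** By Nakayama's lemma $\Theta$ is onto, so $\Theta(\pi Z)=\pi\mathcal X$. We can therefore lift $\mathbf z^0-\mathbf d$ to some $\mathbf z\in Z^{\mathcal R}$ that satisfies exactly
$$\Theta(\mathbf z_{s_i})=0,\qquad\Theta(\mathbf z_p)=[\varphi_p'].\tag{8}$$
Put $M_\delta=\mathfrak m(\mathbf z)$. It lifts $M^0+\delta$.

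**Specializing.** Fix a vertex $t$ and one of the representations $V$. The cocycles representing classes in $\mathrm{Sel}(V\otimes\chi_t\eta)$ form a space of dimension $\dim\mathrm{Sel}(V\otimes\chi_t\eta)+\dim V$, because $V\otimes\chi_t\eta$ has no invariants.

Let $c$ be such a cocycle, scaled to take values in $T$. It vanishes on inertia outside $S\cup t\cup W$, and it factors through $G'$. At a prime of $t\cup W$, the element $\tau$ acts by $\zeta$. So the tame relation gives
$$\pi\,c(\varphi)=(\rho(\varphi)-1)\,c(\tau).\tag{9}$$

By (9) at $W$, the cocycle $c$ defines a map $\mathcal X\to T$, where $\Lambda$ acts on $T$ by evaluation at $t$. The composite $c\circ\Theta$ determines $c$. It kills $[\tau_p]$ for $p\in P\setminus t$. Its classes at $v\in S$ lie in $L_v$, since conjugating $G_v$ as above changes a class only by a scalar. So $c\circ\Theta$ is an element of $C$.

Modify $M_\delta(t)$ by subtracting $(\rho(\varphi_{t_j})-1)/\pi$ from entry $(j,j)$ for each $j$. By (8), and by (9) at the primes of $t$, the image of the modified matrix under $\Phi_V$ kills $c\circ\Theta$. So the modified matrix satisfies (3) with $\chi=\chi_t\eta$.

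The modification lies in $\pi^{N+1}\mathbb M$ by the choice of $X$. This proves (a). ∎

## 6. From monomials to $\pi$-adic digits

**Lemma 6.** *There are a nonempty union $\mathcal S\subset\mathbb M$ of cosets of $\pi^{N+1}\mathbb M$, each containing a realized matrix, and subspaces $H_1,\dots,H_N\subset\overline{\mathbb M}$, such that:*

*(i) if $M\in\mathcal S$ and $h\in H_u$, then $M+\pi^u\tilde h\in\mathcal S$ for some lift $\tilde h\in\mathbb M$ of $h$;*

*(ii) if $N/2+4<u<N$ and $j\neq k$, then $\mathrm{pr}_{jk}(H_u+H_{u+1})=\mathrm{pr}_{jk}\overline{\mathbb M}$.*

*Proof.* A *box* $\square$ on $U\subset\{1,\dots,N\}$ is a choice of two elements of $X_j$ for each $j\in U$. Its $2^{|U|}$ corners are transversals of $U$. For $E\in\overline{\mathbb M}\otimes\bar\Lambda$, let $\nabla_\square E\in\overline{\mathbb M}$ be the alternating sum of the coefficients of $x^I$ over the corners $I$.

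Apply Proposition 1 with $Q$ large. Colour each box on $\{1,\dots,N\}$ by the tuple of subspaces $(\nabla_{\square|U}\mathcal D)_U$. The number of colours is bounded independently of $Q$.

By the product Ramsey theorem, there are subsets $X_j'\subset X_j$ of a common size $Q'$ on which the colour is constant, where $Q'\to\infty$ as $Q\to\infty$. Call this colour $(H_U)_U$. Passing to a subsequence, assume it is independent of $Q$. Put $H_u=\sum_{|U|=u}H_U$.

*Proof of (ii).* Take $m\in\overline{\mathbb M}_{ab}$ with $a,b\notin\{j,k\}$. Choose $U\supset J(a,b)\cup\{j,k\}$ of size $u$, and choose $i\notin U$. Inside the $X'_j$, choose a box $\square$ on $U$ and extend it to a box $\square'$ on $U\cup\{i\}$. Let $p\in X_i'$ belong to $\square'$.

Write a corner of $\square$ as $I\sqcup I'$, with $I$ a transversal of $J(a,b)\cup\{j,k\}$. Then $|I'|>N/2$. With $E,E'$ as in (b) and $\varepsilon=(-1)^{|I'|}$, both
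$$x^{I'}(E+\varepsilon E')\quad\text{and}\quad x_px^{I'}(E-\varepsilon E')$$
lie in $\mathcal D$. We have $\nabla_{\square'}(x_p\,\cdot)=\pm\nabla_\square(\cdot)$. It follows that $2\nabla_\square(x^{I'}E)\in H_u+H_{u+1}$. This element projects to $\pm2m$, and $\ell$ is odd.

*Proof of (i).* Let $|U|=u$, and let $\psi$ be a complex character of $\mathbb M/\pi^{u+1}\mathbb M$ that is nontrivial on $\pi^uH_U$.

Let $t,t'$ be independent uniform vertices of $\prod X_j'$. For $U'\subset U$, let $t^{U'}$ be $t$ with its $U'$-coordinates replaced by those of $t'$. Applying Cauchy–Schwarz $u$ times gives the box inequality of Babai–Nisan–Szegedy and Gowers:
$$\bigl|\mathbb E_t\,\psi(M_\delta(t))\bigr|^{2^u}\le\mathbb E_{t,t'}\,\psi\Bigl(\sum_{U'\subset U}(-1)^{|U'|}M_\delta(t^{U'})\Bigr).$$

With probability at least $1-u/Q'$, the vertices $t,t'$ differ in every coordinate of $U$, and so define a box $\square$. In the inner sum, monomials that miss some $X_j$ with $j\in U$ cancel. Monomials of degree greater than $u$ vanish modulo $\pi^{u+1}$. The inner sum is therefore
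$$\pm\pi^u\nabla_\square(M^0+\delta)\pmod{\pi^{u+1}},$$
whichever lift $M_\delta$ was chosen.

For uniform $\delta\in\mathcal D$, the element $\nabla_\square\delta$ is uniform in $H_U$. Hence
$$\mathbb E_\delta\,\bigl|\mathbb E_t\,\psi(M_\delta(t))\bigr|^{2^u}\le u/Q'.$$
The number of pairs $(U,\psi)$ is bounded independently of $Q$. So we can choose $\delta=\delta_Q$ such that all these Fourier coefficients tend to $0$.

Along a subsequence, the laws of $M_\delta(t)$ on the finite set $\mathbb M/\pi^{N+1}\mathbb M$ converge to a probability measure $\mu$. By Fourier inversion, the image of $\mu$ modulo $\pi^{u+1}$ is invariant under $\pi^uH_u$.

Let $\mathcal S$ be the preimage of the support of $\mu$. It satisfies (i). Each of its cosets contains some $M_\delta(t)$, and hence a realized matrix. ∎

## 7. Proof of Theorem B

Fix $V=V_i$. Write $\Phi=\Phi_V$ and $e=\operatorname{rank}_\Delta T$. The ring $\Delta$ is a possibly noncommutative discrete valuation ring, so matrices over it have elementary divisors.

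For a map $A$ between free $\Delta$-modules, let $\mathrm{rk}_u(A)$ be the number of elementary divisors not divisible by $\pi^u$. Equivalently, it is the minimal number of generators of the image of $A$ modulo $\pi^u$. It depends only on $A$ modulo $\pi^u$. It is subadditive, is nondecreasing in $u$, and does not increase under composition. Put
$$\mathrm{def}_u(M)=\min(\operatorname{rank}_\Delta C,\operatorname{rank}_\Delta C')-\mathrm{rk}_u\Phi(M).$$

**Lemma 7.** *Suppose that $N>|\Delta/\pi^\kappa|^{2e(e+1)}$ and $N/2+4<u\le N-2\kappa-1$. Let $M\in\mathcal S$ have $r:=\mathrm{def}_u(M)>e$. Then there is $M'\in\mathcal S$ with $M'\equiv M\pmod{\pi^u}$ and*
$$\mathrm{def}_{u+2\kappa+1}(M')\le\Bigl(1-\frac1{8\kappa(2e+1)}\Bigr)r.$$

*Proof.* Decompose $C=C_1\oplus C_2$ and $C'=C_1'\oplus C_2'$ so that $\Phi(M)=\mathrm{diag}(A_1,A_2)$. Here $A_1$ is square of size $\mathrm{rk}_u\Phi(M)$, the matrix $\pi^uA_1^{-1}$ is integral, and $A_2\equiv0\pmod{\pi^u}$. Both $C_2$ and $C_2'$ have rank at least $r$.

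*Step 1: avoiding two rows and two columns.* We find an integer $q\ge r/(2e+1)$, indices $j\neq k$, a split injection $\mathsf b:\Delta^q\to C_2$, and a surjection $\mathsf a:C'\to C_2'\to\Delta^q$ such that, modulo $\pi^\kappa$:

* the $j$-th and $k$-th coordinates of $\mathsf b$ vanish;
* $\mathsf a$ kills the $j$-th and $k$-th summands $T$ of $C'$.

If $r>2e$, take any $j\ne k$ and $q=r-2e$. Each of the two conditions costs rank at most $2e$.

If $e<r\le2e$, take $q=1$. Choose a direct summand of $C_2$ and a free quotient of $C_2'$, both of rank $e+1$. Each index $j$ gives maps $\Delta^{e+1}\to T$ and $T\to\Delta^{e+1}$. By the hypothesis on $N$, two indices $j\ne k$ give the same pair of maps modulo $\pi^\kappa$. Take for $\mathsf b$ a primitive vector in the kernel of the first map for $j$. Take for $\mathsf a$ a free rank-one quotient of the cokernel of the second.

*Step 2: a perturbation of large rank.* For $Y\in\mathbb M$, put $\lambda(Y)=\mathsf a\,\Phi(Y)\,\mathsf b\bmod\pi^\kappa$. By Step 1, $\lambda$ factors through $\mathrm{pr}_{jk}$.

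Let $\mathcal L=\lambda(\mathbb M)$, a finite $\mathcal O$-module. By (2), it contains all multiples of $\pi^{\kappa-1}$. Therefore
$$|\mathcal L/\pi\mathcal L|=|\mathcal L[\pi]|\ge|\Delta/\pi|^{q^2}.$$
By Lemma 6(ii), there is $u'\in\{u+\kappa,u+\kappa+1\}$ such that the image of $H_{u'}$ in $\mathcal L/\pi\mathcal L$ has at least $|\Delta/\pi|^{q^2/2}$ elements. By Lemma 6(i), $\lambda$ takes at least this many values on
$$\{Y\in\mathbb M:\ M+\pi^{u'}Y\in\mathcal S\}.$$

A $q\times q$ matrix over $\Delta/\pi^\kappa$ with $\mathrm{rk}_\kappa\le f$ factors through $(\Delta/\pi^\kappa)^f$. So there are at most $|\Delta/\pi|^{2\kappa fq}$ such matrices. Hence some $Y$ in the displayed set has
$$\mathrm{rk}_\kappa\lambda(Y)\ge q/(4\kappa).$$

*Step 3: conclusion.* Write $\Phi(Y)=(Y_{ij})$ in blocks. Integral row and column operations reduce $\Phi(M+\pi^{u'}Y)$ to block diagonal form. The first block has the same elementary divisors as $A_1$. The second is
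$$A_2+\pi^{u'}Y_{22}-\pi^{2u'}Y_{21}(A_1+\pi^{u'}Y_{11})^{-1}Y_{12}\equiv A_2+\pi^{u'}Y_{22}\pmod{\pi^{u'+\kappa}}.$$
By subadditivity,
$$\mathrm{rk}_{u'+\kappa}(A_2)+\mathrm{rk}_{u'+\kappa}(A_2+\pi^{u'}Y_{22})\ge\mathrm{rk}_\kappa(Y_{22})\ge q/(4\kappa).$$
One of the two terms on the left is at least $q/(8\kappa)$. Take $M'=M$ or $M'=M+\pi^{u'}Y$ accordingly. ∎

*Proof of Theorem B.* Start with any $M\in\mathcal S$ and $u=\lfloor N/2\rfloor+5$. For each $V_i$ the initial deficiency is $O(N)$. Since $\kappa$ and $e$ are independent of $N$, a total of $O(\log N)$ applications of Lemma 7 reduce it to at most $e$.

Treat the $V_i$ one after another. Later steps do not change $M$ modulo the power of $\pi$ already reached, so they preserve the earlier bounds. Altogether $u$ increases by $O(\log N)$. For large $N$ it therefore stays in the range allowed by Lemma 7.

Replace the final $M$ by a realized matrix congruent to it modulo $\pi^{N+1}$. For each $V=V_i$,
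$$\operatorname{rank}_\Delta\ker\Phi_V(M)\le\max(0,\operatorname{rank}_\Delta C-\operatorname{rank}_\Delta C')+e.$$
By (1), the kernel has $F$-dimension at most $\max(0,\operatorname{ind}V)+\dim V$. Now (3) proves the theorem. ∎

## 8. Proof of Theorem A

Write $\mathbb Q_\psi$ for the field cut out by a homomorphism $\psi$ on $G_\mathbb Q$.

**Proposition 8.** *For any abelian variety $A/k$, any $S$ and any $K_0$, there is an admissible $\chi$ with $A(k\mathbb Q_\chi)=A(k)$.*

*Proof.* Add to $S$ the primes ramified in $k$. Then $k\otimes\mathbb Q_\chi$ is a field for every admissible $\chi$, so Weil restriction reduces us to $k=\mathbb Q$. Add the primes of bad reduction to $S$.

By Faltings [F], $V=V_\ell(A)\otimes F$ is semisimple, with endomorphism algebra $\mathrm{End}(A)\otimes F$. Write $1=\sum e_i$ as a sum of primitive orthogonal idempotents. Put $V_i=e_iV$, and let $L_{i,v}$ be the $e_i$-part of the local Kummer image. These are Selmer data.

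We claim that $\operatorname{ind}V_i=0$. We have $L_{i,v}=0$ for $v\neq\ell$, and $H^0(G_v,V_i)=0$ for finite $v$. The remaining terms are
$$L_{i,\ell}\cong e_i(\mathrm{Lie}\,A\otimes F),\qquad H^0(G_\infty,V_i)=e_i\bigl(H_1(A(\mathbb C),\mathbb Q)^+\otimes F\bigr).$$
The rational $\mathrm{End}(A)$-modules $\mathrm{Lie}\,A$ and $H_1(A(\mathbb C),\mathbb Q)^+$ become isomorphic over $\mathbb R$, by the uniformization of $A(\mathbb R)^0$. So they have the same character, and the claim follows.

Theorem B gives an admissible $\chi$ with $\mathrm{Sel}(V_i\otimes\chi)=0$ for all $i$. By Kummer theory, the $\chi^{-1}$-eigenspace of $A(\mathbb Q_\chi)\otimes F$ vanishes. The other nontrivial eigenspaces are its conjugates under $\mathrm{Gal}(F/\mathbb Q_\ell)$, so they vanish too.

Thus, for $x\in A(\mathbb Q_\chi)$ and $\sigma\in\mathrm{Gal}(\mathbb Q_\chi/\mathbb Q)$, the point $\sigma x-x$ is torsion. Let $p$ ramify in $\mathbb Q_\chi$. It is totally ramified and $A$ has good reduction there, so $\sigma x-x$ reduces to zero. The ramification index is $\ell<p-1$, so the kernel of reduction is torsion-free. Hence $\sigma x=x$. ∎

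### The case of $\ell$-groups

We combine Proposition 8 with the Scholz–Reichardt construction [Se, §2.1], which is also used in [PR]. Let $|H|=\ell^m$. Enlarge $S$ to contain $\ell$, $\infty$ and the primes ramified in $k$.

Call a homomorphism $\psi$ from $G_\mathbb Q$ to a quotient of $H$ *Scholz* if:

* it is trivial on $G_v$ for $v\in S$;
* each ramified prime $p$ satisfies $p\equiv1\pmod{\ell^m}$, and $\psi(G_p)$ equals the image of inertia.

We show by induction that each quotient $H'$ of $H$ admits a Scholz $\psi$ with $\psi(G_k)=H'$ and $A(k\mathbb Q_\psi)=A(k)$. Let $H_0\subset H'$ be central of order $\ell$, and let $\psi_0$ be a solution for $H'/H_0$.

**A Scholz lift.** The map $\psi_0$ lifts locally everywhere. This is clear at unramified places. At a ramified prime, choose $\varphi_p\in\ker\psi_0$, send it to $1$, and lift $\psi_0(\tau_p)$ arbitrarily.

The Hasse principle for $H^2(G_\mathbb Q,\mathbb Z/\ell)$ gives a global lift $\psi$. After twisting by a Dirichlet character with values in $H_0$, we may assume that $\psi$ ramifies only where $\psi_0$ does.

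Let $v$ run over the finite places of $S$ and the ramified primes. Choose Frobenius elements $\varphi_v\in\ker\psi_0$, so that $\psi(\varphi_v)\in H_0$.

The field $K'=\mathbb Q_{\psi_0}(\mu_{\ell^m})$ is nilpotent over $\mathbb Q$. The splitting field of $x^\ell-a$ is not, for $a\in\mathbb Q^\times\setminus\mathbb Q^{\times\ell}$. So the primes $v$ remain independent in $K'^\times/K'^{\times\ell}$.

By Chebotarev, there is a nontrivial character $G_\mathbb Q\to H_0$, whose conductor is a new prime split in $K'$, taking the value $\psi(\varphi_v)^{-1}$ at each $\varphi_v$. After twisting by it, $\psi$ is Scholz.

**The stabilizing twist.** Apply Proposition 8 to $A$ over $k\mathbb Q_\psi$. Take $K_0=\mathbb Q_\psi(\mu_{\ell^m})$, and take as set of places $S$ together with the primes ramified in $\psi$. View the resulting $\chi$ as having values in $H_0$. Then $\psi\chi$ is Scholz, and
$$A(k\mathbb Q_{\psi\chi})\subset A(k\mathbb Q_\psi\mathbb Q_\chi)=A(k\mathbb Q_\psi).$$

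An inertia group at a prime ramified in $\chi$ fixes $k\mathbb Q_\psi$, and $\psi\chi$ maps it onto $H_0$. So $\psi\chi(G_k)=H'$, and $H_0$ acts trivially on $A(k\mathbb Q_{\psi\chi})$. Therefore
$$A(k\mathbb Q_{\psi\chi})=A(k\mathbb Q_{\psi_0})=A(k).$$
This completes the induction.

### Conclusion

For nilpotent $H$ of odd order, treat the Sylow subgroups in turn, each time replacing $k$ by the field just constructed. Let $L$ be the compositum of the resulting extensions of $\mathbb Q$.

Adding the primes ramified in $L$ to $S$ and repeating gives a new field. So there are infinitely many such $L$.

Finally, let $Y/k$ be a smooth projective geometrically connected curve of positive genus. Choose a finite extension $k'/k$ over which $Y$ embeds in its Jacobian, and apply the result to the Jacobian over $k'$. Then $Y(kL)\subset Y(k')$. Since $kL\cap k'=k$, we get $Y(kL)=Y(k)$. ∎
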